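\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand*{\eqdef}{\stackrel{\mbox{\normalfont\tiny def}}{=}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\E}{\mathop{\mathbb{E}}}
\newcommand*{\eps}{\varepsilon}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\RS}{RS}

\title{Exponentially many permutations\\ with short common subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among any three permutations of $k$ letters, two have a common subsequence of length $k^{1/3}$. We construct $\exp(k^{1/3})$ permutations no two of which have a common subsequence longer than $k^{1/3+o(1)}$. The previous record was $k^{1/3+o(1)}$ permutations. More generally, for every $T$ we determine, up to a factor of $k^{o(1)}$, how long a common subsequence is forced among $T$ permutations. We use the construction to show that the smallest alphabet over which a code of rate $\eps^{1+o(1)}$ can correct a $1-\eps$ fraction of deletions has size $\eps^{-3/2+o(1)}$.
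\end{abstract}

\section*{Introduction}
A \emph{permutation} of a finite alphabet is a word that uses each letter exactly once. We write $\LCS(w,w')$ for the length of a longest common subsequence of the words $w$ and $w'$. For example, \textsc{listen} and \textsc{silent} are permutations of the same alphabet, and \textsc{len} is one of their longest common subsequences. For $2\leq T\leq k!$, define
\[
  L_k(T)\eqdef \min_{\pi_1,\dotsc,\pi_T}\ \max_{i<j}\ \LCS(\pi_i,\pi_j),
\]
where the minimum is over distinct permutations of $[k]\eqdef\{1,\dotsc,k\}$. The quantity $k-\LCS(\pi,\pi')$ is the \emph{Ulam distance}, so $L_k(T)$ describes the trade-off between size and distance for codes in the Ulam metric \cite{fsm,ghk}.

Beame and Huynh-Ngoc \cite{bh} proved that $L_k(3)\geq k^{1/3}$. This inequality underlies the lower bound of Bukh and Zhou \cite{bz} on twins in words, and that of Bukh and Saatashvili \cite{bs} on the most frequent subsequence in a word. The matching construction in \cite{bs} is built from eight permutations with short common subsequences. In such applications many more than three permutations are available, and it is natural to ask how much they force.

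Beame, Blais and Huynh-Ngoc \cite{bbh} posed the problem of finding the asymptotic behavior of $L_k(T)$. They noted that random permutations give $L_k(T)=O(\sqrt k)$ for $T\leq e^{\sqrt k}$, and proved that $L_k(T)\leq 32(Tk)^{1/3}$ for $T\leq \sqrt k$. Bukh and Zhou \cite{bz} improved the latter bound to $O(k^{1/3}+T)$. As far as we know, nothing better than the random bound was known for any $T\geq\sqrt k$. In fact, Bukh and Zhou conjectured that two independent samples from an arbitrary distribution on permutations satisfy $\E[\LCS(\pi,\pi')]\geq \sqrt k$, which would imply $L_k(T)\geq \sqrt k-k/T$. For large $k$, Kammoun \cite{kammoun} proved the conjecture for conjugation-invariant distributions.

Our principal result determines $L_k(T)$, up to a factor of $k^{o(1)}$, in the entire range of~$T$.

\begin{theorem}\label{main thm}
There is an absolute constant $C$ such that, for all $3\leq T\leq k!$,
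\[
  \max\bigl(k^{1/3},\log_k T\bigr)\leq L_k(T)\leq e^{C\log^{4/5}k}\cdot\max\bigl(k^{1/3},\log_k T\bigr).
\]
\end{theorem}

The lower bound is due to \cite{bh,bbh}; our contribution is the upper bound. It says that $\exp(k^{1/3})$ permutations force hardly more than three do. Equivalently, for fixed $\theta\in(0,1)$, the largest set of permutations with pairwise $\LCS$ at most $k^{\theta}$ has
\[
  2\text{ elements if }\theta<1/3,\qquad \exp\bigl(k^{\theta+o(1)}\bigr)\text{ elements if }\theta>1/3.
\]
The case $T=k$ already disproves the conjecture of Bukh and Zhou: the uniform distribution on these $k$ permutations has $\E[\LCS(\pi,\pi')]\leq k^{1/3+o(1)}$. The exponent matches the lower bound of Houdr\'e and Xu \cite{hx}.

We deduce Theorem~\ref{main thm} from a construction that turns any code in the Hamming metric into a set of permutations. Let $\agr(a,b)$ be the number of coordinates in which the vectors $a$ and $b$ agree.

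\begin{theorem}\label{embedding thm}
For every $k\geq 2$ there are a number $\Delta=e^{O(\log^{4/5}k)}$ and a map $a\mapsto\pi_a$ from $[2k]^k$ to the permutations of $[k]$ such that
\[
  \LCS(\pi_a,\pi_b)\leq \Delta\cdot\bigl(k^{1/3}+\agr(a,b)\bigr)\qquad\text{for all }a,b\in[2k]^k.
\]
The map is computable in time polynomial in $k$.
\end{theorem}

Our last result concerns long words over a fixed alphabet. A code $\mathcal W\subset[k]^n$ corrects any fraction of deletions below $1-\eps$ precisely when every two of its words have $\LCS$ at most $\eps n$. Let $A_k(n,\eps)$ be the largest size of such a code, and let
\[
  R_k(\eps)\eqdef\limsup_{n\to\infty}\frac{\log_k A_k(n,\eps)}{n}
\]
be the best rate. A codeword is determined by its first $\lfloor\eps n\rfloor+1$ letters, which gives the Singleton bound $R_k(\eps)\leq\eps$.

How large must the alphabet be for this bound to be nearly attained? Guruswami and Wang \cite{gw} showed that $R_k(\eps)\geq\theta\eps$ if $0<\theta\leq 1/3$, $\eps<1/2$ and $k\geq 64\eps^{-2/(1-\theta)}$. Uniformly random codes need $k$ of order at least $\eps^{-2}$, since two long random words have $\LCS$ about $2n/\sqrt k$ \cite{klm}. On the other hand, Bukh, Guruswami and H\aa stad \cite{bgh} showed that some positive rate is possible as soon as $k\geq 2/\eps$. The answer lies between these two scales.

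\begin{theorem}\label{deletion thm}
There is an absolute constant $C$ such that, for all $k\geq 2$ and $0<\eps<1$,
\begin{alignat*}{2}
  R_k(\eps)&\geq \eps\cdot e^{-C\log^{4/5}k}&\qquad&\text{if }\eps k^{2/3}\geq e^{C\log^{4/5}k},\\
  R_k(\eps)&\leq \eps\cdot C\eps k^{2/3}&&\text{always.}
\end{alignat*}
\end{theorem}

So, if $k=\eps^{-\gamma}$ with $\gamma$ fixed and $\eps\to0$, then the best rate is $\eps^{1+o(1)}$ for $\gamma>3/2$, and is smaller by a power of $\eps$ for $\gamma<3/2$. We do not know how far the factor $e^{C\log^{4/5}k}$ in our theorems can be reduced.

\section{Basic definitions}
Logarithms without a base are natural. We order the prime field $\F_p$ by identifying it with $\{0,1,\dotsc,p-1\}$. Tuples are ordered lexicographically, with the first coordinate being the most significant.

A \emph{chain} in a product $B\times B$ of linearly ordered sets is a set of pairs that can be listed so that both coordinates are non-decreasing. A chain has at most $2\abs{B}-1$ elements.

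For $1\leq r\leq h\leq p$, the \emph{Reed--Solomon code} $\RS_p(h,r)\subset\F_p^h$ consists of the vectors $\bigl(f(0),\dotsc,f(h-1)\bigr)$, where $f$ ranges over the polynomials of degree less than $r$. It has $p^r$ elements, any two of which agree in at most $r-1$ coordinates.

\section{Proof of the lower bound in Theorem \ref{main thm}}
The following is the result of Beame and Huynh-Ngoc \cite{bh} mentioned above. Proofs can also be found in \cite{bbh,bs}.

\begin{lemma}\label{three lemma}
Among any three permutations of an $N$-letter alphabet, some two have a common subsequence of length at least $N^{1/3}$.
\end{lemma}

This gives $L_k(T)\geq k^{1/3}$. For the other bound we recall the argument from \cite{bbh}. If $T$ permutations have pairwise $\LCS$ at most $\ell\leq k-1$, then they induce distinct orders on the letters $1,\dotsc,\ell+1$. Hence $T\leq(\ell+1)!\leq k^{\ell}$.

\section{Proof of the upper bound in Theorem \ref{main thm}}
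The construction has two steps. The first raises the number of permutations from $k^{1/3}$ to more than any fixed power of $k$. The second raises it from there to exponential.

\subsection{Reversing families}
\paragraph{Definition.}
Let $B$ be a finite linearly ordered set, and let $\Omega$ be an alphabet of size $\abs{B}^3$. Suppose that for each element $\alpha$ of a set $\mathcal A$ of \emph{keys} we are given two functions $X_\alpha,Y_\alpha\colon\Omega\to B$. We call this a \emph{$K$-reversing family} if, for every two distinct keys $\alpha,\beta$, there is a coloring of $\Omega$ with at most $K$ colors that has the following property. Whenever distinct $u,v\in\Omega$ have the same color and satisfy
\begin{equation}\label{same cell}
  X_\alpha(u)=X_\alpha(v)\qquad\text{and}\qquad X_\beta(u)=X_\beta(v),
\end{equation}
we have, after possibly interchanging $u$ and $v$,
\begin{equation}\label{reversed}
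  Y_\alpha(u)<Y_\alpha(v)\qquad\text{and}\qquad Y_\beta(u)>Y_\beta(v).
\end{equation}

To see the use of this notion, sort $\Omega$ by the value of $(X_\alpha,Y_\alpha)$ to obtain one permutation for each key. Along a common subsequence of two such permutations the pairs $(X_\alpha,X_\beta)$ form a chain, and each pair occurs at most $K$ times. So the subsequence has length at most $2K\abs{\Omega}^{1/3}$.

The constructions of \cite{bbh,bz} can be viewed as consequences of one fact about quadratic polynomials.

\begin{observation}\label{quadratic}
If a non-zero polynomial $f$ over $\F_p$ of degree at most $2$ vanishes at distinct points $s$ and $t$, then $f'(s)=-f'(t)\neq0$.
\end{observation}
\begin{proof}
We have $f(\zeta)=c(\zeta-s)(\zeta-t)$ with $c\neq0$. So $f'(s)=c(s-t)$ and $f'(t)=c(t-s)$.
\end{proof}

Indeed, take the letters to be the polynomials $f$ of degree at most $2$, and put $X_s(f)=f(s)$ and $Y_s(f)=f'(s)$ for $s\in\F_p$. Two colors suffice to deal with the wrap-around modulo $p$, and the result is essentially the family of Bukh and Zhou. It has only $p$ keys. To get more, we apply this transformation many times to a long vector, regrouping its coordinates into triples in a different way each time.

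\paragraph{Shears.}
Let $\Omega\eqdef\F_p^{3h}$, with the coordinates named $x_1,\dotsc,x_h$, $y_1,\dotsc,y_h$, $z_1,\dotsc,z_h$. For an integer $j\geq0$ and a vector $s\in\F_p^h$, define the \emph{shear} $S_{j,s}\colon\Omega\to\Omega$ to be the map that performs the replacement
\[
  (x_{m+j},\ y_m,\ z_{m-j})\ \longmapsto\ (x_{m+j}+s_my_m+s_m^2z_{m-j},\ \ y_m+2s_mz_{m-j},\ \ z_{m-j})
\]
for every $m$ with $j<m\leq h-j$, and leaves the other coordinates unchanged. Shears are linear and invertible.

We define the \emph{$j$-heights} of the coordinates $x_i$, $y_i$ and $z_i$ to be $i-j$, $i$ and $i+j$, respectively. Thus the triple displayed above consists of the coordinates of $j$-height $m$. The point of the regrouping is that later shears are triangular with respect to this height.

\begin{observation}\label{triangular}
Suppose that $\delta\in\Omega$ vanishes in all coordinates of $j$-height less than $m$, and let $s\in\F_p^h$.
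\begin{enumerate}[label=\alph*)]
\item If $j'\geq j$, then $S_{j',s}\delta$ also vanishes in these coordinates.
\item If $j'>j$, then $S_{j',s}\delta$ agrees with $\delta$ in the coordinates of $j$-height $m$.
\end{enumerate}
\end{observation}
\begin{proof}
The $j$-heights of $x_{i+j'}$, $y_i$ and $z_{i-j'}$ are $i+(j'-j)$, $i$ and $i-(j'-j)$. So $S_{j',s}$ adds to each coordinate a linear combination of coordinates of the same $j$-height if $j'=j$, and of strictly smaller $j$-height if $j'>j$.
\end{proof}

\paragraph{A family with many keys.}
In the next proposition the exponent in the number of keys is quadratic in $r$, whereas the exponent in the number of colors is only linear.

\begin{proposition}\label{many keys}
Let $p$ be a prime, and let $1\leq r\leq h\leq p$. Then there is a $2^hp^{9r}$-reversing family with $\Omega=\F_p^{3h}$ and $B=\F_p^h$ that has $p^{r^2}$ keys.
\end{proposition}
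\begin{proof}
The keys are the sequences $\alpha=(\alpha^{(0)},\dotsc,\alpha^{(r-1)})$ of $r$ elements of $\RS_p(h,r)$. For such a sequence put
\[
  g_\alpha\eqdef S_{r-1,\alpha^{(r-1)}}\circ\dotsb\circ S_{1,\alpha^{(1)}}\circ S_{0,\alpha^{(0)}}.
\]
Let $X_\alpha(u)$ and $Y_\alpha(u)$ be the parts $(x_1,\dotsc,x_h)$ and $(y_1,\dotsc,y_h)$ of $g_\alpha(u)$.

Fix distinct keys $\alpha,\beta$, and let $j$ be the least index with $\alpha^{(j)}\neq\beta^{(j)}$. Write $s\eqdef\alpha^{(j)}$ and $t\eqdef\beta^{(j)}$. The shears with indices $0,\dotsc,j-1$ are the same in $g_\alpha$ and in $g_\beta$. Let $P$ be their composition, which is the identity if $j=0$. In the rest of the proof, height means $j$-height.\medskip

\textsc{The coloring.}
Call a height $m$ \emph{good} if $j<m\leq h-j$ and $s_m\neq t_m$. There are at least $h-2j-(r-1)\geq h-3r$ good heights, and there are three coordinates of each. So at most $9r$ of the $3h$ coordinates have a height that is not good. The color of $u\in\Omega$ consists of the values of $Pu$ in these coordinates, together with the set
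\[
  \{m\in[h] : Y_\alpha(u)_m+Y_\beta(u)_m\geq p\},
\]
where the sum is taken in the integers. This uses at most $2^hp^{9r}$ colors.\medskip

\textsc{Proof of \eqref{reversed}.}
Let $u,v$ be distinct letters of the same color that satisfy \eqref{same cell}. The vector $\delta\eqdef P(u-v)$ is non-zero, and all of its non-zero coordinates have good heights. Let $m$ be the least of these heights. Let $(\delta_0,\delta_1,\delta_2)$ be the values of $\delta$ in the coordinates $(x_{m+j},y_m,z_{m-j})$, and consider the non-zero polynomial
\[
  f(\zeta)\eqdef\delta_0+\delta_1\zeta+\delta_2\zeta^2.
\]

The vector $g_\alpha(u-v)$ is obtained from $\delta$ by applying first $S_{j,s}$, and then shears of larger index. The vector $S_{j,s}\delta$ has $x_{m+j}=f(s_m)$ and $y_m=f'(s_m)$. By Observation~\ref{triangular}, the same is true of $g_\alpha(u-v)$, and the coordinates $y_1,\dotsc,y_{m-1}$ of $g_\alpha(u-v)$ vanish. In other words, we have the following equalities in $\F_p$:
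\begin{align*}
  X_\alpha(u)_{m+j}-X_\alpha(v)_{m+j}&=f(s_m),\\
  Y_\alpha(u)_m-Y_\alpha(v)_m&=f'(s_m),\\
  Y_\alpha(u)_i-Y_\alpha(v)_i&=0\qquad\text{for }i<m.
\end{align*}
They also hold with $\beta$ and $t$ in place of $\alpha$ and $s$.

From \eqref{same cell} we obtain $f(s_m)=f(t_m)=0$. As $m$ is good, $s_m\neq t_m$, and Observation~\ref{quadratic} gives $f'(s_m)=-f'(t_m)\neq0$. Hence $m$ is the first coordinate in which $Y_\alpha(u)$ differs from $Y_\alpha(v)$, and also the first in which $Y_\beta(u)$ differs from $Y_\beta(v)$. Furthermore,
\[
  Y_\alpha(u)_m+Y_\beta(u)_m\equiv Y_\alpha(v)_m+Y_\beta(v)_m\pmod p.
\]
Since $u$ and $v$ have the same color, the two sides either both lie in $[0,p-1]$ or both lie in $[p,2p-2]$. So they are equal as integers. Therefore the non-zero integers $Y_\alpha(u)_m-Y_\alpha(v)_m$ and $Y_\beta(u)_m-Y_\beta(v)_m$ have opposite signs, which proves \eqref{reversed}.
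\end{proof}

\subsection{Definition and properties of the permutations \texorpdfstring{$\Pi_G$}{Pi\_G}}
Fix a $K$-reversing family, and put $q\eqdef\abs{\Omega}=\abs{B}^3$. We now work over the alphabet $\Omega^d$. Each coordinate of a letter will be processed with its own key, which is looked up in a large table. The entry used for the $i$-th coordinate depends on the earlier coordinates, and also on the $X$-values of the \emph{later} ones. Because of this two-sided dependence, an entry that two tables share can contribute only a few letters to a common subsequence.

\paragraph{Definition.}
A \emph{context of level $i$} is an element of $\Omega^{i-1}\times B^{d-i}$. Let $\mathcal C$ be the disjoint union of the sets of contexts of levels $1,\dotsc,d$. A \emph{table} is a function $G\colon\mathcal C\to\mathcal A$.

Given a table $G$ and a letter $u=(u_1,\dotsc,u_d)\in\Omega^d$, define for $i=d,d-1,\dotsc,1$, in this order,
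\begin{equation}\label{recursion}
\begin{aligned}
  c_i(u)&\eqdef\bigl(u_1,\dotsc,u_{i-1};\ \xi_{i+1}(u),\dotsc,\xi_d(u)\bigr),\\
  \xi_i(u)&\eqdef X_{G(c_i(u))}(u_i),\\
  \eta_i(u)&\eqdef Y_{G(c_i(u))}(u_i).
\end{aligned}
\end{equation}
Let $\Pi_G$ be the permutation of $\Omega^d$ that lists the letters in increasing order of
\[
  \bigl(\xi_1(u),\dotsc,\xi_d(u),\ \eta_1(u),\dotsc,\eta_d(u)\bigr),
\]
with ties broken arbitrarily.

\paragraph{Common subsequences.}
For two tables $G,G'$, let $\Lambda(G,G')$ be the number of pairs $(c,c')\in\mathcal C^2$ with $G(c)=G'(c')$.

\begin{proposition}\label{tables}
Any two tables $G,G'$ satisfy
\[
  \LCS(\Pi_G,\Pi_{G'})\leq K^d\bigl(2q^{d/3}+q\Lambda(G,G')\bigr).
\]
\end{proposition}

Let $V$ be the set of letters of a common subsequence of $\Pi_G$ and $\Pi_{G'}$. We write $c_i',\xi_i',\eta_i'$ for the functions that \eqref{recursion} defines from $G'$. The \emph{cell} of a letter $u$ is the pair
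\[
  \kappa(u)\eqdef\Bigl(\bigl(\xi_1(u),\dotsc,\xi_d(u)\bigr),\ \bigl(\xi'_1(u),\dotsc,\xi'_d(u)\bigr)\Bigr)\in B^d\times B^d.
\]

We arrange $V$ into a rooted forest. For $0\leq i\leq d$, the vertices of depth $i$ are the distinct tuples $\bigl(\kappa(u),u_1,\dotsc,u_i\bigr)$ with $u\in V$. The parent of a vertex is obtained by dropping its last entry. The leaves are the vertices of depth $d$, and we identify them with the letters of $V$. The roots are the cells of the letters of $V$. They form a chain in $B^d\times B^d$, and so there are at most $2q^{d/3}$ of them.

Let $i\in[d]$. All leaves $u$ below a given vertex of depth $i-1$ have the same $c_i(u)$ and the same $c_i'(u)$. We call the vertex a \emph{collision} if $G\bigl(c_i(u)\bigr)=G'\bigl(c_i'(u)\bigr)$.

\begin{claim}\label{few children}
A vertex that is not a collision has at most $K$ children.
\end{claim}
\begin{proof}
Say the vertex has depth $i-1$. For the leaves $u$ below it, the keys $\alpha\eqdef G(c_i(u))$ and $\beta\eqdef G'(c_i'(u))$ are distinct and do not depend on $u$. Take the coloring of $\Omega$ associated with $\alpha$ and $\beta$. If there are more than $K$ children, then there are leaves $u,v$ below the vertex such that $u_i$ and $v_i$ are distinct and have the same color.

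As $\kappa(u)=\kappa(v)$, we have $X_\alpha(u_i)=X_\alpha(v_i)$ and $X_\beta(u_i)=X_\beta(v_i)$. So, by \eqref{reversed}, we may assume that $\eta_i(u)<\eta_i(v)$ and $\eta_i'(u)>\eta_i'(v)$. For each $\ell<i$ we have $u_\ell=v_\ell$ and $c_\ell(u)=c_\ell(v)$, and hence $\eta_\ell(u)=\eta_\ell(v)$. Likewise $\eta'_\ell(u)=\eta'_\ell(v)$. Therefore $u$ precedes $v$ in $\Pi_G$, and follows it in $\Pi_{G'}$. This is impossible for two letters of $V$.
\end{proof}

\begin{claim}\label{few collisions}
The collisions have at most $q\Lambda(G,G')$ children in total.
\end{claim}
\begin{proof}
A vertex $\bigl(\kappa(u),u_1,\dotsc,u_i\bigr)$ of depth $i\geq1$ can be recovered from the triple $\bigl(c_i(u),c_i'(u),u_i\bigr)$. Indeed, the triple specifies $i$, the coordinates $u_1,\dotsc,u_i$, and the values $\xi_\ell(u),\xi'_\ell(u)$ for $\ell>i$. The recursion \eqref{recursion} then gives $\xi_\ell(u)$ and $\xi_\ell'(u)$ for $\ell=i,i-1,\dotsc,1$.

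If the parent of the vertex is a collision, then $\bigl(c_i(u),c_i'(u)\bigr)$ is one of the pairs counted by $\Lambda(G,G')$. There are $q$ choices for $u_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tables}]
Mark the roots and the children of the collisions. By Claim~\ref{few collisions}, at most $2q^{d/3}+q\Lambda(G,G')$ vertices are marked. Assign each leaf to its nearest marked ancestor, which might be the leaf itself. The path from this ancestor down to the leaf contains no collision, for the next vertex on the path would then be marked. So, by Claim~\ref{few children}, at most $K^d$ leaves are assigned to each marked vertex.
\end{proof}

\subsection{Putting everything together}
\begin{proof}[Proof of Theorem~\ref{embedding thm}]
We may assume that $k$ is large. Write $\lambda\eqdef\log k$. Choose a prime $p$ between $\exp(\lambda^{1/5})$ and $2\exp(\lambda^{1/5})$, and put
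\[
  h\eqdef\lceil\lambda^{3/5}\rceil,\qquad r\eqdef\lceil2\lambda^{2/5}\rceil.
\]
Then $r\leq h\leq p$, and Proposition~\ref{many keys} provides a $K$-reversing family with
\[
  q=p^{3h}=e^{\Theta(\lambda^{4/5})},\qquad K=2^hp^{9r}=e^{O(\lambda^{3/5})},\qquad\abs{\mathcal A}=p^{r^2}\geq k^4.
\]
Let $d$ be the least integer with $q^d\geq k$. Then $d=O(\lambda^{1/5})$, and so the number $\Delta\eqdef2qK^d$ is $e^{O(\lambda^{4/5})}$.

The number of contexts is
\[
  \abs{\mathcal C}=\sum_{i=1}^dq^{i-1}q^{(d-i)/3}\leq2q^{d-1}\leq2k.
\]
So we may fix a map $\iota\colon\mathcal C\to[k]$ that takes each value at most twice, and an injection $\phi\colon\mathcal C\times[2k]\to\mathcal A$. To $a\in[2k]^k$ we associate the table
\[
  G_a(c)\eqdef\phi\bigl(c,a_{\iota(c)}\bigr).
\]
The equality $G_a(c)=G_b(c')$ holds only if $c=c'$ and $a_{\iota(c)}=b_{\iota(c)}$. Hence $\Lambda(G_a,G_b)\leq2\agr(a,b)$.

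Identify $[k]$ with a fixed subset of $\Omega^d$, and obtain $\pi_a$ from $\Pi_{G_a}$ by deleting all the other letters. Since $q^{d/3}\leq qk^{1/3}$, Proposition~\ref{tables} yields
\[
  \LCS(\pi_a,\pi_b)\leq K^d\bigl(2qk^{1/3}+2q\agr(a,b)\bigr)=\Delta\cdot\bigl(k^{1/3}+\agr(a,b)\bigr).
\]
The maps $\iota$ and $\phi$ can be defined by numbering the contexts and the keys. To compute $\pi_a$, one then runs \eqref{recursion} on each of the $k$ letters and sorts the results.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main thm}]
Pick a prime $Q$ between $k$ and $2k$, and regard $\F_Q$ as a subset of $[2k]$. As $T\leq k!$, the integer $\ell\eqdef\lceil\log_kT\rceil$ is at most $k$. The code $\RS_Q(k,\ell)$ has at least $T$ elements, and any two of them agree in at most $\log_kT$ coordinates. By Theorem~\ref{embedding thm}, the corresponding permutations have pairwise $\LCS$ at most $\Delta\cdot(k^{1/3}+\log_kT)$. If this number is less than $k$, then the permutations are distinct, and so it is an upper bound on $L_k(T)$. If it is at least $k$, then it is an upper bound trivially.
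\end{proof}

\section{Proof of the lower bound in Theorem \ref{deletion thm}}
Let $\Delta$ and $\pi_a$ be as in Theorem~\ref{embedding thm}. It suffices to prove that
\begin{equation}\label{rate bound}
  R_k(\eps)\geq\frac{\eps}{8\Delta\log k}\qquad\text{whenever }16\Delta k^{-2/3}\leq\eps<1.
\end{equation}
Our codewords are random concatenations of the permutations $\pi_a$. Let $n=mk$ for a positive integer $m$, and put $z\eqdef\eps n/(2\Delta)$. The assumption on $\eps$ says that $z\geq8mk^{1/3}$.

\begin{lemma}\label{concatenation}
Let $a_1,\dotsc,a_m,b_1,\dotsc,b_m$ be independent and uniform in $[2k]^k$. Then the words $w\eqdef\pi_{a_1}\dotsb\pi_{a_m}$ and $w'\eqdef\pi_{b_1}\dotsb\pi_{b_m}$ satisfy
\[
  \Pr[\LCS(w,w')>\eps n]\leq e^{-z/2}.
\]
\end{lemma}
\begin{proof}
Given a common subsequence and its occurrences in $w$ and $w'$, consider the pairs $(i,j)$ for which some letter of the $i$-th permutation in $w$ is matched to a letter of the $j$-th permutation in $w'$. These pairs form a chain. So they lie on a lattice path $\Gamma$ from $(1,1)$ to $(m,m)$, each step of which increases one coordinate by $1$. There are at most $4^m$ such paths, and each has $2m-1$ points. Writing $Z_\Gamma\eqdef\sum_{(i,j)\in\Gamma}\agr(a_i,b_j)$, we obtain from Theorem~\ref{embedding thm} that
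\[
  \LCS(w,w')\leq\Delta\cdot\bigl(2mk^{1/3}+\max_\Gamma Z_\Gamma\bigr)\leq\Delta\cdot\bigl(z+\max_\Gamma Z_\Gamma\bigr).
\]
Thus $\LCS(w,w')>\eps n$ implies that $Z_\Gamma>z$ for some $\Gamma$.

Each step of a fixed path $\Gamma$ brings in a vector $a_i$ or $b_j$ that has not appeared before. So the terms of $Z_\Gamma$ are independent, and each is binomial with parameters $k$ and $1/(2k)$. Hence
\[
  \E\bigl[e^{Z_\Gamma}\bigr]=\Bigl(1+\frac{e-1}{2k}\Bigr)^{k(2m-1)}\leq e^{2m}.
\]
By Markov's inequality and the union bound, the probability in the lemma is at most $4^me^{2m-z}\leq e^{4m-z}\leq e^{-z/2}$.
\end{proof}

Sample $\lfloor e^{z/4}\rfloor$ such words independently. There are fewer than $e^{z/2}$ pairs, so with positive probability each pair has $\LCS$ at most $\eps n$. As $\eps<1$, the words are then distinct. Letting $m\to\infty$ proves \eqref{rate bound}.

\section{Proof of the upper bound in Theorem \ref{deletion thm}}
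We cut the codewords into short windows, and apply Lemma~\ref{three lemma} inside each window. For this we need three codewords whose windows have many letters in common. We find them by conditioning on one random letter from every window, in the manner of dependent random choice \cite{fs}.

\begin{lemma}\label{windows}
Let $s,D$ be positive integers with $s\leq Dk^{-2/3}$, and put $m\eqdef\lfloor n/(sD)\rfloor$. If $n\geq2$ and a set $\mathcal W\subset[k]^n$ has at least $n(2k)^m$ elements, then two distinct words in $\mathcal W$ have a common subsequence of length at least $ms/27-1$.
\end{lemma}
\begin{proof}
Split the first $msD$ positions into $m$ consecutive windows of length $sD$. Write $w^{(j)}$ for the part of a word $w$ in the $j$-th window. Call $w^{(j)}$ \emph{rich} if it contains at least $D$ distinct letters. In that case let $\Sigma_j(w)$ consist of the $D$ smallest of them. If $w^{(j)}$ is not rich, then some letter occurs in it at least $s$ times.

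Pick $w\in\mathcal W$ uniformly at random. Given $w$, choose \emph{tags} $\tau_1,\dotsc,\tau_m$ independently, as follows.
\begin{itemize}
\item If $w^{(j)}$ is not rich, then $\tau_j\eqdef(0,\sigma)$, where $\sigma$ is the smallest letter that occurs in $w^{(j)}$ at least $s$ times.
\item If $w^{(j)}$ is rich, then $\tau_j\eqdef(1,\sigma)$, where $\sigma$ is uniform in $\Sigma_j(w)$.
\end{itemize}
Given $\tau\eqdef(\tau_1,\dotsc,\tau_m)$, let $w_1,w_2,w_3$ be independent samples from the distribution of $w$ conditioned on $\tau$. We claim that, for each $j\in[m]$,
\begin{equation}\label{one window}
  \E\bigl[\LCS(w_1^{(j)},w_2^{(j)})\bigr]\geq s/27.
\end{equation}

We prove \eqref{one window} conditionally on the tags $\tau_i$ with $i\neq j$, and on the first entry of $\tau_j$. If that entry is $0$, then a single letter occurs at least $s$ times in both $w_1^{(j)}$ and $w_2^{(j)}$, and we are done. So suppose that $\tau_j=(1,\sigma)$. Let $\nu$ be the distribution of $w$ under our conditioning. Given $w$, the letter $\sigma$ is still uniform in $\Sigma_j(w)$.

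For $x\in[k]$, put $\rho_x\eqdef\nu\{v : x\in\Sigma_j(v)\}$. Then $\Pr[\sigma=x]=\rho_x/D$, and so
\begin{equation}\label{unpopular}
  \Pr\Bigl[\rho_\sigma<\frac{D}{2k}\Bigr]\leq\frac12.
\end{equation}
Given $\sigma=x$, a word $v$ with $x\in\Sigma_j(v)$ has probability $\nu(v)/\rho_x$, and every other word has probability $0$. Therefore, for $v_1,v_2,v_3$ in the support of $\nu$,
\[
  \Pr[\sigma=x,\ w_1=v_1,\ w_2=v_2,\ w_3=v_3]=\frac{\nu(v_1)\nu(v_2)\nu(v_3)}{D\rho_x^2}
\]
if $x\in\Sigma_j(v_1)\cap\Sigma_j(v_2)\cap\Sigma_j(v_3)$, and this probability is $0$ otherwise. Put $I\eqdef\Sigma_j(w_1)\cap\Sigma_j(w_2)\cap\Sigma_j(w_3)$ and $N\eqdef D^3/(27k^2)$. Summing first over $x$, and then over $v_1,v_2,v_3$, we obtain
\begin{equation}\label{small intersection}
  \Pr\Bigl[\rho_\sigma\geq\frac{D}{2k}\text{ and }\abs{I}<N\Bigr]\leq N\cdot\frac{4k^2}{D^3}=\frac{4}{27}<\frac16.
\end{equation}

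By \eqref{unpopular} and \eqref{small intersection}, we have $\abs{I}\geq N$ with probability at least $1/3$. Each of $w_1^{(j)},w_2^{(j)},w_3^{(j)}$ contains a permutation of $I$ as a subsequence. So, when $\abs{I}\geq N$, Lemma~\ref{three lemma} shows that two of them have $\LCS$ at least $N^{1/3}\geq s/3$. The three pairs are identically distributed, and \eqref{one window} follows.

Concatenating the common subsequences from all the windows gives $\E[\LCS(w_1,w_2)]\geq ms/27$. Since $\tau$ takes at most $(2k)^m$ values $t$,
\[
  \Pr[w_1=w_2]=\sum_t\sum_{v\in\mathcal W}\Pr[w=v,\ \tau=t]\cdot\Pr[w=v\mid\tau=t]\leq\sum_t\frac{1}{\abs{\mathcal W}}\leq\frac1n.
\]
So the event $w_1=w_2$ contributes at most $1$ to the expectation, and the lemma follows.
\end{proof}

If $\eps k^{2/3}\geq1/56$, then the upper bound in Theorem~\ref{deletion thm} follows from $R_k(\eps)\leq\eps$. Otherwise, put
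\[
  D\eqdef\Bigl\lfloor\frac{1}{28\eps}\Bigr\rfloor,\qquad s\eqdef\lfloor Dk^{-2/3}\rfloor.
\]
Then $D\geq1/(56\eps)>k^{2/3}$, and so $s$ is positive and $s\geq Dk^{-2/3}/2$. As $n\to\infty$, we have $ms/27-1=(1+o(1))\,n/(27D)$, which eventually exceeds $\eps n$. Hence Lemma~\ref{windows} gives $A_k(n,\eps)<n(2k)^m$ for all large $n$. We conclude that
\[
  R_k(\eps)\leq\frac{\log_k(2k)}{sD}\leq\frac{4k^{2/3}}{D^2}\leq4\cdot56^2\cdot\eps^2k^{2/3}.
\]

\end{document}
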